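# Linear-size circuits for the approximate quantum Fourier transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum Fourier transform (QFT) on $n$ qubits is a basic component of quantum algorithms, where it is normally used in approximate form. Its gate count has been lowered several times since Coppersmith's $O(n\log n)$ circuit, but has remained superlinear. In this paper we show that the correct order is $n$. More precisely, we construct Clifford+T circuits with $O(n)$ gates that approximate the QFT in operator norm with error $2^{-n^{c}}$, for an absolute constant $c>0$. For inverse-polynomial error, the depth is polylogarithmic. The starting point is the generation of a Fourier mode by a cascade of two-tap layers, used by Franco, Fresca, Manzoni and Zunino to analyze convolutional networks. We arrange this cascade so that its deep levels are rarely active, and we prove that rarely active gates are cheap when they run in many parallel copies. A matching lower bound shows that the number of T gates is also of optimal order.

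## 1 Introduction

Quantum algorithms for factoring, discrete logarithms and phase estimation rely on a fast implementation of the discrete Fourier transform (Shor, 1997; Kitaev, 1995). On $n$ qubits, this is the unitary map

$$F_n:|x\rangle\mapsto\psi_x:=2^{-n/2}\sum_{y=0}^{2^n-1}e^{2\pi\mathrm ixy/2^n}|y\rangle .$$

The vector $\psi_x$ is a Fourier mode sampled on a dyadic grid, and a single such mode is cheap. Franco et al. (2022, Lemmas 1 and 2) generate it, up to a reordering, by $n$ doubling layers $\mathbf w\mapsto[\mathbf w,z\mathbf w]$ with a bounded number of weights each. In quantum notation, their cascade is the well-known product formula (Cleve et al., 1998)

$$\psi_x=\bigotimes_{j=0}^{n-1}\frac{|0\rangle+e^{2\pi\mathrm i\theta_j}|1\rangle}{\sqrt2},\qquad\theta_j:=2^{j-n}x\bmod1. \tag{1}$$

The difficulty is to make one circuit serve all frequencies. Each multiplier in (1) then has to be obtained from the digits of $x$, and about $\log(n/\varepsilon)$ digits per layer matter at accuracy $\varepsilon$. Afterwards, $x$ has to be erased. We show that both tasks can be done at a constant average cost per layer.

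### Literature review

Coppersmith (1994) gave an exact circuit with $O(n^2)$ gates and an approximate one with $O(n\log(n/\varepsilon))$ gates. Cleve and Watrous (2000) reached logarithmic depth in the approximate case, and used fast integer multiplication to obtain exact circuits of size $O(n\log^2n\log\log n)$. Ahokas, Cleve and Hales (2003) combined truncation with multiplication to get the size

$$O\big(n(\log\log(n/\varepsilon))^2\log\log\log(n/\varepsilon)\big).$$

Shah (2025) obtained $O(n(\log\log n)^2)$, asked whether this can be lowered, and suggested $n\log\log n$ as a target. The latest improvements, by Kayal et al. (2026), also draw on multiplication, for which no circuits of linear size are known. They record a question of Aaronson, whether the exact QFT has circuits of size $O(n)$.

Other works optimize the number of T gates (Nam et al., 2020) or the depth and workspace (Kahanamoku-Meyer et al., 2025). To our knowledge, no linear bound was available for the approximate transform, even with constant error and arbitrary two-qubit gates.

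Our main tool has precedents in two areas. In classical computation, sparse requests can be routed through expanders (Pippenger, 1996). The resulting compaction circuits have size linear up to powers of $\log^*n$ (Asharov et al., 2021), and selecting $n/\log^3n$ out of $n$ bits takes linear size (Holmgren and Rothblum, 2024). We need linear size at constant density, for requests of many lengths at once. In quantum computation, Berry et al. (2014) stored control registers of low Hamming weight in compressed form, and Belovs and Yolcu (2023) charged queries according to the probability that they are made. Theorem 1 below is a statement of this kind for gates.

### Our contribution

We consider unitary Clifford+T circuits with ancillas and arbitrary connectivity. Errors are measured in operator norm, and the ancillas must be returned to zero up to that error. Formal definitions, and the standard facts (F1)–(F3) that we use, are in the Appendix. Our main result is the following.

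**Theorem 2.** *There is an absolute constant $C$ such that, for all $n\ge1$ and $0<\varepsilon\le1/2$, the transform $F_n$ is implemented with error $\varepsilon$ by a Clifford+T circuit with*

- *i) at most $C(n+\log^C(1/\varepsilon))$ gates and qubits,*
- *ii) at most $Cn$ gates and qubits if $\varepsilon\ge2^{-n^{1/200}}$,*
- *iii) depth at most $C\log^C(n/\varepsilon)$.*

Together with the lower bounds of Proposition 1, this has three consequences.

1. For constant or inverse-polynomial error, the gate complexity of the QFT is $\Theta(n)$, both over Clifford+T and over arbitrary two-qubit gates.
2. In the same range, the optimal number of T gates is $\Theta(n)$.
3. The accuracy contributes an additive term to the size, instead of a factor multiplying $n$.

The result concerns the approximate transform. The question about exact circuits is not answered here.

The proof of Theorem 2 comes after several preliminary results. Section 2 constructs codes for sparse vectors, and Boolean circuits of linear size that convert between them. Section 3 uses these to simulate rarely active gates. Section 4 expresses the QFT through such gates. Section 5 proves the lower bounds, and Section 6 lists what remains open.

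## 2 Compression of sparse registers

This section is classical. We want to manipulate a sparse random vector at a cost proportional to its compressed length. Its short segments are occasionally overloaded, and a circuit cannot know in advance where this will happen. We therefore send the overloaded segments, whatever their length, to a few shared subcircuits.

We start with a standard expander. In a bipartite multigraph, let $S$ be a set of left vertices. A right vertex is a *private neighbour* of $i\in S$ if it is joined to $S$ by exactly one edge, and that edge starts at $i$. Let $\rho(S)$ be the set of elements of $S$ with no private neighbour.

**Lemma 1.** *Let $\alpha=2^{-23}$. For every even $M$ there is a bipartite multigraph from $[M]$ to $[M/2]$, of left degree 16, such that $|\rho(S)|\le|S|/4$ whenever $|S|\le\alpha M$.*

*Proof.* Choose the right endpoints independently and uniformly. Reveal in order the $16s$ edges of a set of size $s$. Each repeats an earlier endpoint with conditional probability at most $32s/M$. For $1\le s\le\alpha M$, the probability that some set of size $s$ has at least $2s$ repeats is at most

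$$\binom Ms\binom{16s}{2s}\Big(\frac{32s}M\Big)^{2s}\le\Big(\frac{2^{16}e^3s}M\Big)^s\le4^{-s}.$$

These bounds sum to less than one. With fewer than $2s$ repeats, at most $4s$ edges share their endpoint with another edge. Hence $16|\rho(S)|\le4s$. $\square$

Given the indicator of $S$, a circuit of size $O(M)$ and logarithmic depth finds $\rho(S)$ and chooses a private neighbour for every other element of $S$. Iterating this operation assigns distinct neighbours to all of $S$, but takes about $\log M$ rounds. The next proof avoids that loss by running one round at each node of a tree and merging the leftovers of siblings.

Consider $M$ copies of the complete binary tree of height $L$, with leaves at height zero. A node of height $\ell$ carries a request bit, at most $w(\ell+1)$ input bits and at most $w(\ell+1)$ output bits, where $w\ge1$. Let $f_\ell$ map the inputs of a subtree of height $\ell$ to its outputs.

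**Lemma 2.** *Fix $K\ge1$. Let $M$ be a power of two with $\log M\le2^L$, and let each $f_\ell$ have a Boolean circuit of size at most $s_\ell\le M$ and depth at most $d$. There is a Boolean circuit of size $O_K(wM2^L)$ and depth $d+\operatorname{polylog}(M2^L)$ that evaluates $f_\ell$ on every requested subtree, and outputs zero elsewhere, provided that*

- *i) no requested node has a requested proper ancestor in the same tree,*
- *ii) each node of height $\ell$ is requested in at most $KM/(2^\ell s_\ell)$ trees.*

*Proof.* Put $\kappa=\alpha/(2K)$. Let $\sigma_\ell$ be the largest integer $\sigma\ge0$ with $2^\sigma\le\kappa s_\ell$, or zero if there is none. The circuit has stages $\tau=0,\dots,\max_\ell\sigma_\ell$, and stage $\tau$ holds $M_\tau=2^{-\tau}M$ trees.

A request of height $\ell$ moves from stage to stage, together with the inputs of its subtree, until it reaches stage $\sigma_\ell$. It changes tree but keeps its position within the tree. At stage $\sigma_\ell$, every node of height $\ell$ in every tree has its own circuit for $f_\ell$, with outputs masked by the request bit. Since $2^{-\sigma_\ell}s_\ell\le2/\kappa$, these circuits have total size $O_K(M2^L)$.

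It remains to pass from stage $\tau$ to stage $\tau+1$ without collisions. For a node $v$ of height $\ell$, let $A_v\subset[M_\tau]$ be the set of trees in which $v$ is requested if $\sigma_\ell>\tau$, and the empty set otherwise. Let $P_v$ be the union of $A_u$ over $u=v$ and the ancestors of $v$. If $\sigma_\ell>\tau$, then $1/s_\ell\le\kappa2^{-\tau-1}$. Thus (ii) gives

$$|P_v|\le\sum_{\ell\ge0}2^{-\ell}KM\kappa2^{-\tau-1}=\alpha M_\tau/2 .$$

Use the graph of Lemma 1 on $[M_\tau]$. Going up the tree, define $S_v=P_v$ at a leaf, and

$$S_v=P_v\cup\rho(S_{v'})\cup\rho(S_{v''})$$

at a node with children $v',v''$. By induction, $|S_v|\le\alpha M_\tau$.

Going down, we construct injective maps $\mu_v:S_v\to[M_{\tau+1}]$ that follow edges of the graph. At the root, iterate $\rho$ until the set is empty, and assign to each element a private neighbour in the round in which it disappears. That neighbour is not adjacent to any other element still present, so the map is injective.

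Now let $v$ have parent $u$. The set $P_u\cup\rho(S_v)$ is contained in both $S_u$ and $S_v$, and on it we put $\mu_v=\mu_u$. Every other element of $S_v$ receives one of its private neighbours with respect to $S_v$. Such a neighbour cannot be the image of another element of $S_v$, so $\mu_v$ is injective.

For $i\in P_v$, send the inputs of node $v$ from tree $i$ to tree $\mu_v(i)$. For $i\in A_v$, send the request bit as well. A child's map agrees with its parent's map on $P_u$, so each requested subtree arrives whole in one tree. By injectivity, the moved subtrees do not overlap. Hence (i) and (ii) hold at the next stage. The outputs return along the same edges.

Computing the maps takes $O(M_\tau)$ gates per node and $O(M_\tau\log M)$ at the root. Moving the data takes $O(wM_\tau2^L)$ gates, because $\sum_\ell(\ell+1)2^{-\ell}$ converges. Summing over $\tau$ gives the size bound. There are at most $1+\log M$ stages, and the routing between two of them has polylogarithmic depth. $\square$

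We now define the codes. Let $m$ be a sufficiently large power of two, let $N$ be the largest power of two not exceeding $m^{1/8}$, and put $M=m/N\ge N^7$. Consider a vector $z$ of length $m$ whose entries are strings of one, two or three bits. Its support is the set of positions of its nonzero entries.

A *scale* is a power of two $b\le\sqrt N$. We use the dyadic intervals of lengths $2^\ell b\le N$, and call those of length $b$ *cells*. An interval $I$ is *light* if it contains at most $|I|/b$ nonzero entries. The code has the following fields:

- every interval of length $2^\ell b$ has a counter of $\ell+1$ bits and, if $\ell\ge1$, a mark bit;
- every cell has a value field, an offset field of $\log b$ bits, and two pattern bits.

On a light interval $I$ of length $2^\ell b$, the counter holds the number of nonzero entries. If $\ell\ge1$ and both halves are light, the mark is zero and the halves are coded recursively.

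Otherwise, the mark (if present) is one, and $I$ is stored as a list in the manner of Elias (1974). The $i$th cell holds the value of the $i$th nonzero entry and its position modulo $b$. The pattern bits hold the string $1^{n_1}0\,1^{n_2}0\cdots1^{n_{2^\ell}}0$, where $n_i$ counts the nonzero entries located in the $i$th cell. All unused bits inside $I$ are zero.

The *code of $z$ at scale $b$* exists if all $M$ intervals of length $N$ are light, and it consists of their codes. It determines $z$ and has $O(m\log(2b)/b)$ bits. The zero vector has the zero code. At scale 1 the code always exists, and it can be computed from $z$, and conversely, with $O(m)$ gates.

A random set $S\subset[m]$ is *$p$-sparse* if $\Pr(J\subset S)\le p^{|J|}$ for every $J\subset[m]$. This property passes to subsets and to mixtures of distributions.

**Lemma 3.** *For every scale $b\ge2$ there is a family $\mathcal G_b$ of subsets of $[m]$ with the following properties.*

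- *i) If $33b^4p\le1$, a $p$-sparse set lies outside $\mathcal G_b$ with probability at most $2^{-m^{1/20}}$.*
- *ii) Consider either the conversion between the codes of a bit vector $z$ at scales $b/2$ and $b$, or the conversion at scale $b$ between the code of a vector $z$ and the codes of its component bit vectors. In each direction it has a Boolean circuit of size $O(m\log b/b)$ and depth $\operatorname{polylog}(m)$. Whenever the support of $z$ lies in $\mathcal G_b$, all these codes exist and the circuit is correct.*

*Proof.* Regard the intervals of length $N$ as $M$ trees of height $L=\log(N/b)$, whose leaves have length $b$. Fields of intervals of length $b/2$ are attached to the leaf containing them. We may then take $w=O(\log b)$ in Lemma 2. Also, $2^L\ge\sqrt N\ge\log M$.

Let $f_\ell$ perform the conversion on one interval of length $2^\ell b$, by decoding and encoding again. A list on an interval of length $\Lambda$ can be expanded or formed with $O(\Lambda^2\log(2\Lambda))$ gates: compute prefix counts and compare every entry with every position. Do this for all dyadic subintervals and select the relevant ones. This gives $f_\ell$ polylogarithmic depth and size at most $s_\ell=C_0(2^\ell b)^3\le M$, with $C_0\geq1$ absolute.

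Put

$$k_\ell=\lceil2^\ell/6\rceil,\qquad K=6C_0\sup_{\ell\ge0}2^{4\ell-k_\ell},\qquad t_\ell=KM/(2^\ell s_\ell).$$

A node of height $\ell$ is *crowded* if its interval contains at least $k_\ell$ elements of $S$. Let $\mathcal G_b$ consist of the sets $S$ for which no root is crowded and each node of height $\ell$ is crowded in at most $t_\ell$ trees.

To prove (i), note that a node is crowded in $t$ given trees with probability at most $q_\ell^t$, where

$$q_\ell=\binom{2^\ell b}{k_\ell}p^{k_\ell}\le(6ebp)^{k_\ell}\le b^{-3}2^{-k_\ell}.$$

We have $t_\ell\ge6Mq_\ell$ and $t_\ell\ge M/N^4\ge N^3$. With $t=\lfloor t_\ell\rfloor+1$, the node is therefore crowded in too many trees with probability at most $(eMq_\ell/t)^t\le2^{-N^3}$. Including the roots, the total failure probability is at most

$$2N2^{-N^3}+M2^{-\sqrt N/6}\le2^{-m^{1/20}}$$

for large $m$.

To prove (ii), let $S\in\mathcal G_b$ be the support of $z$. The *load* of an interval $I$ is the number of nonzero entries in $I$, summed over the input vectors. It lies between $|S\cap I|$ and $3|S\cap I|$. Call $I$ *calm* if its load is at most $|I|/b$. A calm interval is light for every vector and scale on either side of the conversion. The roots are calm, since they are not crowded.

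Visit each tree from its root. At a visited internal node, visit both children if both are calm, and otherwise request the node. At a visited leaf, make a request if its load is nonzero. On a visited interval, every code involved restricts to the code of that interval.

These decisions take $O(\ell+1)$ gates at a node of height $\ell$. Indeed, if an input mark is set there, some child is not calm. If none is set, the counters of the children give their loads.

Every requested node is crowded and has no requested proper ancestor. Lemma 2 therefore produces the correct outputs on all requested subtrees. The remaining leaves have zero code. The remaining internal nodes have mark zero, and their counters are obtained by adding those of their children. The total size is $O(wM2^L)=O(m\log b/b)$. $\square$

## 3 Simulation of rarely active gates

We now apply these codes to quantum circuits. A gate that fixes $|0\dots0\rangle$ does nothing when all its qubits are zero. We say that it is *active* when they are not all zero. If such a gate is applied in many places and is rarely active, it is enough to apply it to the value fields of a code.

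A *program of width $m$* acts on some *plain* qubits and on some *rows*. A row consists of $m$ qubits, one in each *column*, and starts at zero. The input ranges over the unit vectors of a subspace $\mathcal H$ of states of the plain qubits. There are two kinds of instruction.

- A *plain block* is a Clifford+T circuit on the plain qubits.
- A *step* chooses at most three rows and a unitary $g$ on that many qubits, and applies $g$ in every column. Disjoint lists of $m$ plain qubits may take the place of rows.

Each step is given an *activity* $p\in[0,1]$. The value $p=1$ is always allowed. A smaller value is allowed under three conditions: the step involves no plain qubits; $g$ fixes $|0\dots0\rangle$; and, for every input, measuring its rows just before the step would give a $p$-sparse set of active columns. The *weight* of the program is

$$W=1+\sum_{\text{steps}}p^{1/5}.$$

**Theorem 1.** *Let $m$ be a sufficiently large power of two, and let $2^{-m^{1/25}}\le\delta\le1/2$. Let $\mathcal P$ be a program of width $m$ and weight $W$, with $r\le m^{1/25}$ steps and with plain blocks of total size $s$ and total depth $d$. There is a Clifford+T circuit $\widetilde{\mathcal P}$, acting on the plain qubits and on ancillas, with*

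- *i) size at most $s+O(mW)$,*
- *ii) depth at most $d+r\operatorname{polylog}(m/\delta)$,*

*such that, for every unit vector $\phi\in\mathcal H$,*

$$\big\|\widetilde{\mathcal P}(\phi\otimes|0\rangle)-(I\otimes\mathcal E)\mathcal P(\phi\otimes|0\rangle)\big\|\le\delta. \tag{2}$$

*Here $\mathcal E$ is a linear contraction from the rows to the ancillas, independent of $\phi$, with $\mathcal E|0\rangle=|0\rangle$.*

*Proof.* Give a step of activity $p$ the largest scale $b\ge2$ with $33b^4p\le1$, or the scale $b=1$ if there is none. Then

$$\log(2b)/b=O(b^{-4/5})=O(p^{1/5}+m^{-1/20}).$$

It is therefore enough to spend $O(m\log(2b)/b)$ gates on each step, and $O(m)$ further gates overall.

The conversions of Lemma 3 can be made reversible at the same cost. By (F1), compute the new code on fresh qubits, and then erase the old code by the opposite conversion. This is exact on basis states whose support lies in $\mathcal G_b$.

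*Storage.* Every row is kept in coded form. It starts at the scale of its first step, which costs nothing because its code is zero. It stays coded after its last step.

Between consecutive steps on a row, of scales $b,b'$ and activities $p,p'$, we change its scale by successive doublings or halvings. No instruction acts on the row in between, so its measurement distribution is constant. A gate that fixes zero does not change the set of active columns. Hence the support of the row is both $p$-sparse and $p'$-sparse, and Lemma 3(i) applies to each of these conversions.

Their costs decrease geometrically with the scale, and we charge their sum to the step with the smaller scale. Each step is charged at most six times.

*Execution.* At scale 1, decode the rows, apply $g$ in all columns, and encode again. At scale $b\ge2$, merge the codes of the rows into the code of their joint vector, apply $g$ to each of the $m/b$ value fields, and split the code again.

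The middle operation acts exactly as the step does. Indeed, $g$ fixes the zero string and preserves the span of the nonzero strings. The placement of the values, and all other fields, depend only on the support.

*Error.* At each moment let $\mathcal E$ send a basis state of the rows to its current codes, or to the zero vector if one of these codes does not exist. This is a contraction. Let $X$ be a conversion, let $\mathcal E,\mathcal E'$ be the encodings before and after it, and let $\Psi$ be the state of the original program at that moment. We have $X\mathcal E=\mathcal E'$ on the basis states whose relevant support lies in $\mathcal G_b$. Consequently,

$$\|X\mathcal E\Psi-\mathcal E'\Psi\|\le2\cdot2^{-m^{1/20}/2}.$$

There are $O(r\log m)$ conversions, so their errors sum to at most $\delta/2$ for large $m$.

*Gate set.* By (F3), each step now needs, besides Clifford+T gates, a bounded number of layers that apply one gate $\operatorname{diag}(1,z)$ to $m/b$ qubits. Such a layer multiplies a basis state by $z^h$, where $h$ is the Hamming weight of those qubits.

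Following Gidney (2018), compute $h$ with $O(m/b)$ gates, apply $\operatorname{diag}(1,z^{2^i})$ to its $i$th digit, and erase $h$. Only $O(r\log m)$ phase gates remain in the whole circuit. By (F3), they can be approximated with total error $\delta/2$ using

$$O\big(r\log m\,\log^4(m/\delta)\big)=O(m)$$

gates. Each step has been replaced by $O(\log m)$ subcircuits of depth $\operatorname{polylog}(m/\delta)$, which gives (ii). $\square$

## 4 Synthesis and identification of Fourier modes

As in Kitaev (1995) and Cleve and Watrous (2000), we split the transform into

$$|x\rangle|0\rangle\ \longmapsto\ |x\rangle\psi_x\ \longmapsto\ |0\rangle\psi_x .$$

For each arrow we write a program in which every factor of (1) contributes a bounded weight.

Until the proof of Theorem 2, assume that $n$ is sufficiently large and that $2^{-n^{1/200}}\le\varepsilon\le1/2$. Put

$$B=\lceil\log^2(n/\varepsilon)\rceil,\qquad\delta=\varepsilon/8,$$

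and let $m$ be the least power of two with $mB\ge n$. Since $B=O(n^{1/100})$, Theorem 1 applies to programs with $O(B^3)$ steps. If such a program has weight $O(B)$, its steps cost $O(n)$ gates and depth $\operatorname{polylog}(n/\varepsilon)$.

We write $x/2^n=\sum_{k\ge1}2^{-k}x_k$ and $y=\sum_{j\ge0}2^jy_j$, padding both expansions with zeros. Thus

$$\theta_j=\sum_{k\ge1}2^{-k}x_{j+k}.$$

The indices $0\le j<mB$ are called *sites*. Each column handles $B$ consecutive sites, and all columns run the same circuit.

At every step of our programs, the state will have the form $\sum_\omega c_\omega\phi_\omega\otimes\Omega_\omega$. Here the $\phi_\omega$ are orthonormal states of the input registers, either $|x,y\rangle$ or $\psi_x$, and each $\Omega_\omega$ is a product over columns. Measuring rows then gives a mixture of distributions with independent columns. To justify an activity $p$, it is therefore enough to check that the gate is active with probability at most $p$ in each column, for each $\omega$.

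We store vectors of $\mathbb C^q$ in *unary*: the basis vector $e_i$ is the state of $q$ qubits with a single one, at position $i$. The following staircase is standard.

**Lemma 4.** *For every unit vector $v\in\mathbb C^q$, $q\ge2$, there is a circuit $G=G_{q-1}\cdots G_1$ such that*

- *i) $G_i$ acts on the qubits $i,i+1$ and fixes $|00\rangle$ and $|11\rangle$,*
- *ii) $Ge_1=v$,*
- *iii) if $G$ is run with result $\xi\in\mathbb C^q$, or $G^{-1}$ is run on $\xi$, then gate $i$ is active with probability at most $\sum_{k\ge i}|\xi_k|^2$.*

*Proof.* Choose $G_i$ to leave amplitude $v_i$ at position $i$ and pass the rest to position $i+1$. The last gate also sets the phase of $v_q$. For (iii), the gates $G_i,\dots,G_{q-1}$ preserve the total probability of the positions $k\ge i$. $\square$

The first arrow comes from running the doubling cascade in the frequency variable. Its $k$th multiplier is $1+O(2^{-k})$, so the $k$th level will be needed only with probability $O(2^{-k})$.

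**Lemma 5.** *The map $|x,y\rangle\mapsto e^{2\pi\mathrm ixy/2^n}|x,y\rangle$ is implemented with error $\varepsilon/2$ by a Clifford+T circuit of size $O(n)$ and depth $\operatorname{polylog}(n/\varepsilon)$.*

*Proof.* Put $z_k=e^{2\pi\mathrm i2^{-k}}$ and $u_{jk}=y_jx_{j+k}$. The required phase is $\prod_j\prod_{k\ge1}z_k^{u_{jk}}$. Dropping the factors with $k>B$ causes an error of at most $2\pi n2^{-B}\le\varepsilon/4$. We give an exact program for the others.

Each column first copies into rows the at most $3B$ digits that it needs, and erases them at the end. It applies the factors with $k=1,2$ directly. These are $O(B)$ steps of activity one.

*Expansion.* Fix a site and omit its index. Let $\Pi_k=\prod_{i=3}^kz_i^{u_i}$, with $\Pi_2=1$. As a function of $u_k$, the passage from $\Pi_{k-1}$ to $\Pi_k$ is the layer $\mathbf w\mapsto[\mathbf w,z_k\mathbf w]$. Separating its sum and difference gives

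$$\Pi_k=\frac{1+z_k}2\,\Pi_{k-1}+\frac{1-z_k}2\,(-1)^{u_k}\Pi_{k-1}.$$

Expanding the first term repeatedly, we obtain

$$\zeta:=\Pi_B=c_0+\sum_{k=3}^Bc_k(-1)^{u_k}\Pi_{k-1},\qquad|c_0|\le1,\quad0<|c_k|\le\pi2^{-k}.$$

The coefficients do not depend on $x$ or $y$. Since $\sum_{k\ge3}|c_k|<1$, we can write $c_0=c_1+c_2$ with $|c_1|=|c_2|$ and $\sum_{k=1}^B|c_k|=2$.

Let $v=\sum_{k=1}^B\sqrt{|c_k|/2}\,e_k$. Let $D$ be the diagonal unitary whose $k$th entry is $c_k/|c_k|$, multiplied by $(-1)^{u_k}\Pi_{k-1}$ if $k\ge3$. Then $v^*Dv=\zeta/2$.

We use one round of oblivious amplitude amplification, as in Berry et al. (2015). With $R=I-2vv^*$, direct computation gives

$$v\ \xrightarrow{D}\ Dv\ \xrightarrow{R}\ Dv-\zeta v\ \xrightarrow{D^*}\ v-\zeta D^*v\ \xrightarrow{R}\ -\zeta D^*v\ \xrightarrow{D}\ -\zeta v. \tag{3}$$

Thus we prepare $v$, apply (3), undo the preparation and correct the sign. This produces the phase $\zeta$ and returns the register to zero. All sites perform each arrow before the next arrow begins.

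In every vector of (3), the $k$th coordinate has squared modulus $O(2^{-k})$. Let $G$ be the circuit of Lemma 4 for $v$. Then $R=GZ_1G^{-1}$, where $Z_1$ is a sign flip on the first qubit. In all uses of $G$ or $G^{-1}$, gate $k$ therefore has activity $O(2^{-k})$.

*The diagonal operator.* It remains to apply $D$ at all sites of a column; $D^*$ is treated in the same way. Let $t_{jk}$ indicate that the unary register of site $j$ is at a position at least $k$. Compute these bits by CNOT gates for $k=B,\dots,3$. The gates of index $k$ have activity $O(2^{-k})$.

We need the products $u_{jk}t_{jk}$, but we can afford to touch each input digit only a bounded number of times. Suppose that $a$ is any bit and that $\tau_3,\dots,\tau_B$ are bits with $\Pr(\tau_k=1)=O(2^{-k})$. Using fresh qubits, and CNOT and Toffoli gates, compute

$$o_k=\tau_k\vee o_{k+1}\quad(k=B,\dots,3),\qquad d_3=a\,o_3,\qquad d_k=d_{k-1}o_k\quad(k=4,\dots,B),$$

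where $o_{B+1}=0$. Then $d_k=a\,o_k$, so one more Toffoli gate gives $d_k\tau_k=a\tau_k$. Only one gate touches $a$. All other gates of index $k$ have activity $O(2^{-k})$, so the procedure has bounded weight.

Apply it first for each site $j$, with $a=y_j$ and $\tau_k=t_{jk}$. Apply it next for each digit $a=x_i$ of the column, with $\tau_k=y_{i-k}t_{i-k,k}$, taken as zero if $i-k$ is not a site of the column. This yields all the bits $u_{jk}t_{jk}$.

Now apply the following phases:

- $z_k$, if $u_{jk}t_{jk}=t_{j,k+1}=1$;
- $-1$, if $u_{jk}t_{jk}=1$ and the register of site $j$ is at position $k$;
- $c_k/|c_k|$, if that register is at position $k$.

Their product is $D$, and each has activity $O(2^{-k})$. Finally, erase the auxiliary bits by reversing their computation.

The program has $O(B^2)$ steps and weight $O(B\sum_k2^{-k/5})=O(B)$, and it returns all rows to zero. Theorem 1 completes the proof. $\square$

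For the second arrow, we estimate each $\theta_j$ to constant precision. The estimate must almost never fail, and yet use only small shifts on average. A smooth window provides both properties, because its Fourier series can be truncated at little cost. Franco et al. (2022) smooth their signals for the same purpose, and such windows were studied in phase estimation by Imai and Hayashi (2009).

**Lemma 6.** *There is a Clifford+T circuit of size $O(n)$ and depth $\operatorname{polylog}(n/\varepsilon)$ that maps every unit vector $\sum_xc_x|x\rangle\psi_x$ to within $\varepsilon/2$ of $|0\rangle\sum_xc_x\psi_x$. The ancillas are zero in both vectors.*

*Proof.* We use the classical window of Ingham (1934). Let $\beta$ be the density of a sum of independent variables, the $i$th uniform on $[-i^{-3/2}/48,\ i^{-3/2}/48]$. It is even and supported in $[-1/16,1/16]$, and we regard it as a function on $\mathbb R/\mathbb Z$.

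Its Fourier coefficient $\hat\beta(r)$ is a product of factors $\sin(s)/s$, and those with $i\le(|r|/48)^{2/3}$ have modulus at most $1/2$. Hence

$$|\hat\beta(r)|\le2^{-\lfloor(|r|/48)^{2/3}\rfloor},\qquad\eta:=\sum_{|r|>B}|\hat\beta(r)|\le\frac{\varepsilon}{8\sqrt n}, \tag{4}$$

where the last inequality holds for large $n$. Put $Q=2B+1$ and

$$\xi_\theta=Z^{-1}\sum_{|r|\le B}\hat\beta(r)e^{2\pi\mathrm ir\theta}|r\rangle\in\mathbb C^Q,$$

where $Z\ge1$ normalizes the vector. It is stored in unary, in order of increasing $|r|$.

We describe in four parts a program $\mathcal P$ that takes $\psi_x$ on plain qubits, leaves it unchanged, and computes $x$ with high probability.

*1. Preparation.* Prepare $\xi_0$ at every site by Lemma 4. By (4), this has bounded weight per site.

*2. Shift.* Let $r_j$ be the value at site $j$, and put $Y=\sum_j2^jr_j$. Subtracting $Y$ modulo $2^n$ from the input register multiplies $\psi_x$ by $\prod_je^{2\pi\mathrm ir_j\theta_j}$. This leaves site $j$ in the state $\xi_{\theta_j}$.

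To compute $Y$, number the sites of a column from $0$ to $B-1$, and let $U_k=\sum_j2^j[r_j\ge k]$. Compute the digits of $U_B,\dots,U_1$ in this order by CNOT gates. By (4), the gates for $U_k$ have activity $O(k^{-11})$.

Next compute $Y_k=Y_{k+1}+U_k$, starting from $Y_{B+1}=0$. Each addition uses $2B$ full adders, made of CNOT and Toffoli gates, which write all sums and carries on fresh qubits. The gates of a full adder are inactive when its three inputs are zero.

Write $\operatorname{wt}$ for the number of ones in a binary expansion. The number of carries in an addition $a+a'$ is $\operatorname{wt}(a)+\operatorname{wt}(a')-\operatorname{wt}(a+a')$. In particular, $\operatorname{wt}$ is subadditive. The expected number of full adders with a nonzero input in addition $k$ is therefore at most

$$2\sum_{k'\ge k}\mathbb E\operatorname{wt}(U_{k'})=O(Bk^{-10}).$$

The distribution of the $r_j$ is the same for all inputs and columns. We may thus take the activity of each gate to be its exact probability of being active. By concavity of $p^{1/5}$, addition $k$ has weight $O(Bk^{-2})$.

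We obtain $Y_1=\sum_j2^j\max(r_j,0)<2^{2B}$ with total weight $O(B)$. Treat the negative parts in the same way, and copy both results to plain qubits. Once shifted to their places in $Y$, the results of the even columns do not overlap, and neither do those of the odd columns. Hence four $n$-bit additions or subtractions, in a plain block, subtract $Y$. Afterwards, erase the copies and all intermediate bits.

*3. Test.* Choose a smooth real function $f$ on $\mathbb R/\mathbb Z$ that equals $0$ on $[-1/16,5/16]$ and $\pi/2$ on $[7/16,13/16]$. Put $g_0=\cos f$, $g_1=\sin f$ and

$$h_a(t)=g_{a(0)}(t)\,g_{a(1)}(t-1/4),\qquad a=(a(0),a(1))\in\{0,1\}^2.$$

Identify $\mathbb C^Q$ with the functions on the grid $Q^{-1}\mathbb Z/\mathbb Z$, under the uniform probability measure, through $|r\rangle\leftrightarrow e^{-2\pi\mathrm irt}$. Since $\sum_ah_a^2=1$, the map

$$V\xi=\sum_a(h_a\xi)\otimes|a\rangle$$

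is an isometry. We store its output in a second unary register, with $4Q$ positions $(r,a)$ in order of increasing $|r|$.

Let $\xi^{(l)}$ be the part of $\xi_\theta$ on the input positions $l,\dots,Q$. The coordinate $(r,a)$ of $V\xi^{(l)}$ has modulus at most

$$\sum_{k\equiv r\ (\mathrm{mod}\ Q)}\big(|\hat h_a|*|\hat\beta|\big)(k).$$

The convolution decays faster than every power, and all indices in this sum satisfy $|k|\ge|r|$. Moreover, $\|\xi^{(l)}\|^2=O(l^{-20})$. Uniformly in $\theta$ and $B$, it follows that

$$\sum_{k\ge i}\big|(V\xi^{(l)})_k\big|^2=O\big(\min(i^{-20},l^{-20})\big)=O\big((il)^{-10}\big). \tag{5}$$

Let $G^{(l)}$ be the circuit of Lemma 4, on the output register, for the vector $Ve_l$. For $l=Q,\dots,1$, apply $(G^{(l)})^{-1}$, swap input qubit $l$ with output qubit 1, and apply $G^{(l)}$.

By induction, the component in the output register before round $l$ is $V\xi^{(l+1)}$. It is orthogonal to $Ve_l$, so output qubit 1 is zero just before the swap. After the round, the component is $V\xi^{(l)}$. The procedure therefore implements $V$.

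By (5) and Lemma 4, the gates of index $i$ in round $l$ have activity $O((il)^{-10})$. The swap has activity $O(l^{-20})$. Thus each site uses $O(B^2)$ steps of bounded total weight.

*4. Reading the digits.* At each site $j$, extract the label $a_j$. Each of its two bits is a parity of output qubits, which we accumulate from the last position to the first. By (5), the gate at position $i$ has activity $O(i^{-10})$. Copy the labels to plain qubits, and compute

$$\tilde x_{n+1}=0,\qquad\tilde x_{j+1}=a_j(\tilde x_{j+2})\quad(j=n-1,\dots,0).$$

This is a prefix computation in the monoid of maps from $\{0,1\}$ to itself. By (F1) and (F2), it is a plain block of linear size and polylogarithmic depth.

*Correctness.* Call a label $a$ *wrong* for site $j$ if $a(x_{j+2})\ne x_{j+1}$. Since

$$\theta_j-x_{j+2}/4\in x_{j+1}/2+[0,1/4),$$

the function $h_a$ of a wrong label vanishes within distance $1/16$ of $\theta_j$. At all other points $t$, we have $\beta(t-\theta_j)=0$, so $|\xi_{\theta_j}(t)|\le\eta$ by (4). Site $j$ therefore has a wrong label with probability at most $\eta^2$. If no site $j<n$ has a wrong label, then $\tilde x=x$.

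We have shown that $\mathcal P(\psi_x\otimes|0\rangle)=\psi_x\otimes\Omega_x$, where the part of $\Omega_x$ with $\tilde x\ne x$ has norm at most $\sqrt n\,\eta$. The program has $O(B^3)$ steps and weight $O(B)$. Let $\widetilde{\mathcal P}$ be its simulation from Theorem 1.

Our circuit applies $\widetilde{\mathcal P}$, adds $\tilde x$ bitwise modulo 2 to the register holding $x$, and applies $\widetilde{\mathcal P}^{-1}$. Since (2) is an operator norm bound, it remains valid in the presence of that register. After the first operation, the state is within $\delta$ of

$$(I\otimes\mathcal E)\sum_xc_x|x\rangle\psi_x\Omega_x .$$

The bitwise addition commutes with $I\otimes\mathcal E$. After it, the state is within $\delta+2\sqrt n\,\eta$ of $(I\otimes\mathcal E)\sum_xc_x|0\rangle\psi_x\Omega_x$. By (2) again, this last vector is within $\delta$ of $|0\rangle\,\widetilde{\mathcal P}\big(\sum_xc_x\psi_x\otimes|0\rangle\big)$. The final error is at most $2\delta+2\sqrt n\,\eta\le\varepsilon/2$. $\square$

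We can now prove the main result.

**Theorem 2.** *There is an absolute constant $C$ such that, for all $n\ge1$ and $0<\varepsilon\le1/2$, the transform $F_n$ is implemented with error $\varepsilon$ by a Clifford+T circuit with*

- *i) at most $C(n+\log^C(1/\varepsilon))$ gates and qubits,*
- *ii) at most $Cn$ gates and qubits if $\varepsilon\ge2^{-n^{1/200}}$,*
- *iii) depth at most $C\log^C(n/\varepsilon)$.*

*Proof.* Suppose first that $n$ is large and $\varepsilon\ge2^{-n^{1/200}}$. Apply Hadamard gates to $n$ ancillas, and then the circuit of Lemma 5. Up to error $\varepsilon/2$, this maps $\sum_xc_x|x\rangle|0\rangle$ to $\sum_xc_x|x\rangle\psi_x$. Apply Lemma 6 and swap the two registers. The total error is at most $\varepsilon$, the size is $O(n)$, and the depth is $\operatorname{polylog}(n/\varepsilon)$.

In all other cases, $n=O(\log^{200}(1/\varepsilon))$. Coppersmith's exact circuit, compiled by (F3), then has size and depth

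$$O\big(n^2\log^4(n/\varepsilon)\big)=O\big(\log^{404}(1/\varepsilon)\big).$$

This also gives (ii) for bounded $n$. Finally, a circuit of size $s$ needs at most $n+2s$ qubits. $\square$

*Remark 1.* The graph of Lemma 1 is the only object chosen at random. It can be replaced by the explicit lossless expanders of Capalbo et al. (2002), with a different constant degree and a different $\alpha$.

*Remark 2.* Theorem 2 also applies in the setting of Franco et al. (2022). Up to reshaping, a two-qubit gate acts on the vector of amplitudes as a convolution with four complex channels and kernel size one. Adding and discarding ancillas are padding and truncation. Hence a linear convolutional network with $O(\log(1/h))$ weights approximates, in operator norm, the whole discrete Fourier transform on a grid of step $h=2^{-n}$. This is the order needed in their Lemma 2 for a single mode. The price is that the hidden signals have length $h^{-O(1)}$.

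## 5 Optimality of the bounds

The total number of gates is easily bounded from below. For T gates, Beverland et al. (2020) proved a linear bound for the exact transform. We include a proof for constant error, which combines the stabilizer decompositions of Bravyi et al. (2019) with a fourth-moment bound as in Haug and Piroli (2023).

**Proposition 1.** *Suppose that a circuit implements $F_n$ with error $1/2$.*

- *i) If it consists of one- and two-qubit gates, it has at least $n/2$ gates.*
- *ii) If it is a Clifford+T circuit, it has at least $n/21-3$ gates $T^{\pm1}$.*

*Proof.* On input $|0\rangle$, an untouched input qubit stays at zero, whereas every qubit of $\psi_0$ is $(|0\rangle+|1\rangle)/\sqrt2$. The error would be at least $1/\sqrt2$. This proves (i).

For (ii), assume $n\ge6$ and take $x=\lfloor2^n/3\rfloor$. Let $\Psi=\psi_x\otimes|0\rangle$, on $q$ qubits in all. The projector onto a stabilizer state $\varphi$ is the average of $2^q$ distinct Pauli strings, with signs. Hölder's inequality and (1) give

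$$|\langle\varphi,\Psi\rangle|^8\le2^{-q}\sum_P\langle\Psi,P\Psi\rangle^4=\prod_{j=0}^{n-1}\Big(1-\tfrac14\sin^2(4\pi\theta_j)\Big),$$

where $P$ ranges over all Pauli strings. For $j\le n-6$, the number $\theta_j$ is within $1/64$ of $1/3$ or $2/3$, so the corresponding factor is at most $7/8$.

Each gate $T^{\pm1}$ is a combination of the identity and a sign flip, with coefficients whose moduli sum to at most $\sqrt2$. With $t$ such gates, the output on $|x\rangle|0\rangle$ is a combination of stabilizer states whose coefficients have moduli summing to at most $2^{t/2}$. Its overlap with $\Psi$ is at least $1/2$. Hence

$$\tfrac12\le2^{t/2}(7/8)^{(n-5)/8},$$

which implies $t\ge n/21-3$. $\square$

## 6 Conclusions

We have shown that the approximate QFT modulo $2^n$ has gate complexity and T-count $\Theta(n)$, for every error between $2^{-n^{1/200}}$ and $1/2$. The proof uses no fast multiplication. It confines the fine corrections in the Fourier cascade to branches of small probability, and it stores those branches in compressed form. Theorem 1 does not refer to the Fourier transform, and it applies to any computation with this structure.

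The result is asymptotic. Its constants are very large, and we have not optimized the exponent $1/200$. For much smaller errors, the earlier circuits remain better.

Several questions stay open. Our codes overflow with small but positive probability, so the method does not give an exact transform of linear size. We also do not know whether linear size is compatible with depth $O(\log n)$ or with $o(n)$ ancillas, or whether it can be achieved for arbitrary moduli.

## Appendix

Logarithms are in base two, $[M]=\{1,\dots,M\}$, and $\operatorname{polylog}(u)$ denotes a bound $C\log^C(2u)$ with $C$ absolute.

**Definition 1.** A *Boolean circuit* has gates of fan-in at most two and arbitrary fan-out. Its size counts gates, inputs and outputs.

**Definition 2.** A *Clifford+T circuit* is a sequence of Hadamard gates, CNOT gates, gates $\operatorname{diag}(1,\mathrm i)$, gates $T=\operatorname{diag}(1,e^{\mathrm i\pi/4})$, and their inverses. Its size is the number of gates. Its depth is the number of layers of gates on disjoint qubits.

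**Definition 3.** A circuit $\mathcal C$ *implements $U$ with error $\varepsilon$* if $\|\mathcal C(\phi\otimes|0\rangle)-U\phi\otimes|0\rangle\|\le\varepsilon$ for every unit vector $\phi$, where $|0\rangle$ is the zero state of the ancillas.

We use the following standard facts.

- **(F1)** If $f$ has a Boolean circuit of size $s$ and depth $d\geq1$, then $|u,v\rangle\mapsto|u,v\oplus f(u)\rangle$ has an exact Clifford+T circuit of size $O(s)$ and depth $O(d\log(2s))$. This is the construction of Bennett (1973), with fan-out performed by trees of CNOT gates. If a bijection and its inverse both have such circuits, the bijection can be applied in place at the same order of cost.

- **(F2)** All prefixes of a product of $n$ elements of a fixed finite monoid can be computed in size $O(n)$ and depth $O(\log n)$. The same holds for the sum or difference of two $n$-bit integers (Ladner and Fischer, 1980). A tree of adders computes the Hamming weight of $n$ bits in size $O(n)$ and depth $O(\log^2n)$.

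- **(F3)** Every unitary on at most three qubits is a product of a bounded number of CNOT gates, Hadamard gates and phase gates $\operatorname{diag}(1,z)$ (Barenco et al., 1995). By the Solovay–Kitaev theorem, a phase gate is implemented with error $\delta\le1/2$ by $O(\log^4(1/\delta))$ Clifford+T gates (Dawson and Nielsen, 2006). Its scalar factor relative to $SU(2)$ is supplied by a diagonal element of $SU(2)$ acting on an ancilla.
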